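# Product-form digit sets and the Favard length of self-similar sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal D\subset\mathbb Z^2$ be a non-collinear set of $b$ digits, and let $T$ be the self-similar set with $bT=T+\mathcal D$. Every projection of $T$ is a self-similar set on the line, and at most countably many of them are tiles. For every such $\mathcal D$ without exact overlaps, we determine the exact order of the average length of the projections of the $b^{-n}$-neighbourhood of $T$. Only two orders occur. The order is $(\log n)/n$ if some projection of $\mathcal D$ is an affine image of a strict product-form digit set, and it is $1/n$ otherwise. Tile digit sets of any other kind have no effect on the order.## 1. Introduction

Let $b\ge2$ be an integer and let $\mathcal D\subset\mathbb R^s$ be a finite set of digits. The equation $bT=T+\mathcal D$ has exactly one non-empty compact solution,
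$$T=T(b,\mathcal D)=\Big\{\sum_{j\ge1}b^{-j}d_j:\ d_j\in\mathcal D\Big\}.$$
We write $\mathcal D_n=\mathcal D+b\mathcal D+\dots+b^{n-1}\mathcal D$ and $\mathcal D_0=\{0\}$. If $s=1$, $\#\mathcal D=b$ and $T$ has positive measure, then $T$ tiles the line and $\mathcal D$ is called a *tile digit set*. The oldest examples are the *strict product-forms*
$$b^{l_0}\mathcal E_0\oplus\dots\oplus b^{l_r}\mathcal E_r,\qquad \mathcal E_0\oplus\dots\oplus\mathcal E_r=\{0,1,\dots,b-1\},\quad 0\in\mathcal E_i,\quad l_i\ge0 .$$
There are many others. Lai, Lau and Rao [LLR] classified them for $b=p^\alpha q$ as modulo product-forms of higher order, using the cyclotomic factors of the mask polynomial; see [LR] for general $b$. We need the following results of Lagarias and Wang and of Odlyzko.

**Theorem 1.1** ([LW], [O]). *Let $\mathcal D\subset\mathbb R$ have at most $b$ elements.*

*(i) If $T(b,\mathcal D)$ has positive measure, then $\mathcal D$ is an affine image of a set of $b$ integers.*

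*(ii) $T(b,\mathcal D)$ is a finite union of non-degenerate intervals if and only if $\mathcal D$ is a non-degenerate affine image of a strict product-form.*

(Odlyzko assumes $\min\mathcal D=0$ and that every positive number has an expansion with digits in $\mathcal D$. This holds once $T$ contains an interval $[0,\epsilon]$.)

By (i), a typical real digit set gives a null set. We ask how fast the measure is lost along a linear family of digit sets. Let $\mathcal D\subset\mathbb Z^2$ be non-collinear with $\#\mathcal D=b$. For $\theta\in S^1$ put $x_\theta=\pi_\theta x=\langle x,\theta\rangle$, so that $\pi_\theta T=T(b,\pi_\theta\mathcal D)$. Let $L_n(\theta)$ be the measure of the $b^{-n}$-neighbourhood of $\pi_\theta T$. The average
$$\mathrm{Fav}_n=\frac1{2\pi}\int_{S^1}L_n(\theta)\,d\theta$$
is the *Favard length*, or Buffon needle probability, of the $b^{-n}$-neighbourhood of $T$.

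The problem of finding its rate of decay was posed by Peres and Solomyak [PS]. When $\#\mathcal D_n=b^n$ for all $n$, Mattila [Mat] gives $\mathrm{Fav}_n\ge c/n$. Bateman and Volberg [BaV] improved this to $c(\log n)/n$ for the four-corner Cantor set and the Sierpiński gasket; see also [CSS, Appendix A]. Several random Cantor sets have order $1/n$ ([PS], [CSS]).

The upper bounds are much weaker. Bond and Volberg [BoV] proved $Ce^{-c\sqrt{\log n}}$ in general. Nazarov, Peres and Volberg [NPV] obtained $n^{-1/6+\epsilon}$ for the four-corner set. Further power bounds were found under tiling or cyclotomic hypotheses in [LZ], [BLV] and [LM]. Marshall [Mar] reached $n^{-1/5+\epsilon}$ for the four-corner set, and exponents near $1/3$ for some other product sets. See [JMMR] for nearly sharp bounds for certain other deterministic sets.

We call $\theta$ a *product-form direction* if $\pi_\theta\mathcal D$ satisfies Theorem 1.1(ii). Our main result is the following.

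**Theorem 1.2.** *Let $\mathcal D\subset\mathbb Z^2$ be non-collinear with $\#\mathcal D=b$, and let $n\ge2$.*

*(i) If $\#\mathcal D_k<b^k$ for some $k$, then $\mathrm{Fav}_n\le Ce^{-cn}$.*

*(ii) If $\mathcal D$ has a product-form direction, then $\mathrm{Fav}_n\asymp(\log n)/n$.*

*(iii) In all other cases, $\mathrm{Fav}_n\asymp1/n$.*

Part (i) is elementary. By (ii) and (iii), Mattila's bound is attained precisely when no projection is a strict product-form. The two sets treated in [BaV] fall under (ii).

**Example 1.3.** Let $b=4$ and $\mathcal D=\{(0,0),(1,0),(6,0),(3,1)\}$. The first coordinates are a complete residue set, so one projection is a tile and (i) does not occur. Up to affine maps, the strict product-forms are $\{0,1,t,t+1\}$ with $t=2\cdot4^l$. No three points of such a set have gaps in the ratio $1:5$. Hence $\mathrm{Fav}_n\asymp1/n$. If $(6,0)$ is replaced by $(2,0)$, the order becomes $(\log n)/n$.

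For $b=25$ and $\mathcal D=\{0,1,2,6,9\}^2$, the bound in [Mar] is $n^{-1/3+\epsilon}$. The polynomial $1+X+X^2+X^6+X^9$ has roots off the unit circle, whereas the mask polynomial of a strict product-form has none. So the true order is $1/n$.

The proof follows the increments $\Delta_k(\theta)$ of the $L^2$-energy of the projected measure. We show that $L_n$ is roughly at most $1/(n\Delta_k)$, as in Kolmogorov's estimate for a critical branching process. This requires estimates for triples of cylinders as well as pairs. Jensen's formula then places $1/\Delta_k$ just outside $L^1(S^1)$. We gain enough to reach $L^1$ unless the projected mask polynomial is a telescoping product of cyclotomic polynomials, and this happens only in product-form directions.

The Riesz products and the iteration of stacks come from [PS] and [NPV]. Poisson kernels were used in this problem in [BoV], and positive definiteness (Salem's trick) in [NPV] and [BLV]. Freezing the direction on short arcs is the usual linearization for projections, as in [HS]. The lower bound in (ii) adapts [BaV].

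The paper is arranged as follows. Section 2 contains the estimates for the mask polynomial and for pairs. Section 3 passes from energy to length. Section 4 studies product-form directions, and Section 5 bounds the energy increments from below. Theorem 1.2 is proved in Section 6, and Section 7 has some remarks.

## 2. Mask polynomials and projected energies

Until Section 6 we assume that $\#\mathcal D_n=b^n$ for all $n$. Note that $b\ge3$. Constants $c,C>0$ depend only on $\mathcal D$ and may change from line to line. Put $e(t)=e^{2\pi it}$ and $r_0=\max_{d\in\mathcal D}|d|$.

For $a\in\mathcal D_n$, the points of $b^ra+\mathcal D_r\subset\mathcal D_{n+r}$ are the *descendants* of $a$, and $a$ is their *ancestor*. Grouping points by their ancestors gives, for $t\ge1$ and $x\in\mathbb R^2$,
$$\#(\mathcal D_n\cap B(x,t))\le Ct,\qquad \sum_{a\in\mathcal D_n}\frac1{1+|a-x|}\le C(n+1).\tag{2.1}$$

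**Lemma 2.1.** *We have $b^{-n-r}\sum|a-a'|^{-2}\le Cb^{-cr}$, where the sum is over $a,a'\in\mathcal D_{n+r}$ with different ancestors in $\mathcal D_n$.*

**Proof.** We use an argument of Schief [Sc]. Choose $p\ge1$ and $a^*\in\mathcal D_p$ maximizing $\#(\mathcal D_p\cap B(a^*,4r_0))$. By maximality, for any $a_1\in\mathcal D_q$, all points of $\mathcal D_{q+p}$ in $B(b^pa_1+a^*,4r_0)$ descend from $a_1$.

Suppose that the word of $a^*$ occurs in the word of $a$ between the places $n+1$ and $n+r/2$. Then $|a-a'|\ge b^{r/2}$ for all $a'$ in the sum, and by (2.1) the sum over $a'$ is at most $Cb^{-r/2}$. The other $a$ form a proportion at most $Cb^{-cr}$, and for them the sum over $a'$ is at most $C$. $\square$

**Lemma 2.2.** *Let $F:S^1\times\mathbb R\to[0,\Lambda]$ be $\Lambda$-Lipschitz in $\theta$ and vanish for $|s|>C_0$. Suppose that $\int F(\theta,s)\,ds\le\epsilon$ for $\theta\in\Gamma$. Then, for $v\in\mathbb Z^2\setminus\{0\}$,*
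$$\int_\Gamma F(\theta,v_\theta)\,d\theta\le C\Big(\frac\epsilon{|v|}+\frac\Lambda{|v|^2}\Big),\qquad C=C(C_0).$$

**Proof.** We may assume $|v|\ge2C_0$. The set $\{|v_\theta|\le C_0\}$ consists of two arcs of length at most $4C_0/|v|$, on which $|dv_\theta/d\theta|\ge|v|/2$. If an arc contains some $\theta^*\in\Gamma$, use $F(\theta,v_\theta)\le F(\theta^*,v_\theta)+C\Lambda/|v|$ on it. $\square$

The mask polynomial and its Riesz products are
$$P(\eta)=\sum_{d\in\mathcal D}e(\langle d,\eta\rangle),\qquad \Sigma_n(\eta)=b^{-n}\prod_{j=0}^{n-1}|P(b^j\eta)|^2=b^{-n}\sum_{a,a'\in\mathcal D_n}e(\langle a-a',\eta\rangle).$$
Thus $\Sigma_n\le b^n$, $\int_{\mathbb T^2}\Sigma_n=1$ and $\Sigma_n(\eta)=\Sigma_j(\eta)\Sigma_{n-j}(b^j\eta)$.

**Lemma 2.3.** *There is $\gamma\in(0,1/2)$ such that:*

*(i) $\int_{\mathbb T^2}\Sigma_j\Sigma_n\le Cb^{(1-\gamma)j}$ for $0\le j\le n$;*

*(ii) $\int_{\{\eta\in\mathbb T^2:\,|P(\eta)|\le t\}}\Sigma_n(b^j\eta)\,d\eta\le Ct^c$ for $j\ge0$ and $t\ge b^{-n}$.*

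**Proof.** (i) This is a count of Erdős–Kahane type. Since $\mathcal D$ is non-collinear, $|P|=b$ at only finitely many points of $\mathbb T^2$. So for each $q$ there is $\kappa_q<1$ such that $|P|\le\kappa_qb$ outside $C_0$ of the $b$-adic squares of side $b^{-q}$, with $C_0$ independent of $q$.

Cut the first $j$ digits of $\eta$ into blocks of length $q$. If $\Sigma_j(\eta)>b^{(1-\gamma)j}$, then all but $C_q\gamma j+1$ blocks take one of $C_0$ values. Choose $q$ large and then $\gamma$ small. These $\eta$ then lie in $Cb^{j/2}$ $b$-adic squares of side $b^{-j}$. Each such square contributes at most $b^{2j}\cdot b^{-2j}$ to the integral. The rest of the torus contributes at most $b^{(1-\gamma)j}$.

(ii) The zero set of $P$ is a finite union of points and real algebraic curves. By the Łojasiewicz inequality, $|P|$ is bounded below by a constant times a power of the distance to it. Hence, for $t\le1$, the set $\{|P|\le t\}$ lies in $Cb^q$ $b$-adic squares of side $b^{-q}$, where $q\le n$ and $b^{-q}\le Ct^c$.

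Put $i=\max(q-j,0)$. The measure $\Sigma_{n-i}(b^{i+j}\eta)\,d\eta$ gives each square mass $b^{-2q}$. By the Cauchy–Schwarz inequality for this measure and (i), the integral is at most $C(b^{-q}b^{(1-\gamma)i})^{1/2}\le Cb^{-\gamma q/2}$. $\square$

Let $\mu$ be the self-similar probability measure on $T$ with equal weights, and let $\mu_\theta$ be its projection. Let $\nu_r=b^{-r}\sum_{a\in\mathcal D_r}\delta_{b^{-r}a_\theta}$. We often suppress $\theta$ in the notation. We have
$$\hat\mu_\theta(\xi)=\hat\nu_r(\xi)\,\hat\mu_\theta(b^{-r}\xi),\qquad |\hat\nu_r(b^r\zeta)|^2=b^{-r}\Sigma_r(\zeta\theta).\tag{2.2}$$
Put $\varphi(s)=(1-|s|)_+$ and $\varphi_k(s)=b^k\varphi(b^ks)$, and define
$$g_k(s)=\iint\varphi_k\big(s+(x-y)_\theta\big)\,d\mu(x)\,d\mu(y),\qquad E_k=g_k(0),\qquad \Delta_k=E_{k+1}-E_k.$$
The function $g_k$ is even, vanishes for $|s|>3r_0$, and is $Cb^{2k}$-Lipschitz in $(\theta,s)$. Self-similarity gives
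$$g_{k+r}(s)=b^{-r}\sum_{a,a'\in\mathcal D_r}g_k\big(b^rs+(a-a')_\theta\big).\tag{2.3}$$
We have $\hat g_k(\xi)=|\hat\mu_\theta(\xi)|^2\hat\varphi(b^{-k}\xi)$, where $\hat\varphi(\xi)=(\sin\pi\xi/\pi\xi)^2\ge\hat\varphi(b\xi)$. So $g_k$ and $g_k-g_l$ are positive definite for $k\ge l$, and
$$0\le g_k\le E_k,\qquad |g_k-g_l|\le E_k-E_l,\qquad c\le E_k\le E_{k+1}\le bE_k.\tag{2.4}$$
Moreover,
$$L_k\ge\frac1{E_k},\qquad \int_{S^1}E_k\le C(k+1),\qquad \int_I|\hat\nu_r|^2\le CE_r\ \text{ for intervals } |I|\le b^r.\tag{2.5}$$
The first bound is the Cauchy–Schwarz inequality. The second follows from (2.1) and (2.3). For the third, integrate $|\hat\nu_r|^2$ against a tent of width $cb^r$. By positive definiteness the integral is largest when the tent is centred at $0$, and there $|\hat\nu_r|\le2|\hat\mu_\theta|$.

**Lemma 2.4.** *Let $W(\zeta)=\min(|\zeta|,\zeta^{-2})$. For $j\ge0$ and $k\ge l$,*
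$$\iint\Sigma_j(\zeta\theta)\,|\hat g_k(\zeta)-\hat g_l(\zeta)|^2\,d\zeta\,d\theta\le Cb^{-\gamma l},\qquad \iint|\hat\nu_j(\xi)|^4\,W(b^{-j}\xi)\,d\xi\,d\theta\le Cb^{-\gamma j}.$$

**Proof.** In polar coordinates, the first integral is at most
$$C\int_{\mathbb R^2}\Sigma_j(\eta)\,|\hat\mu(\eta)|^4\min\big(b^{-4l}|\eta|^3,|\eta|^{-1}\big)\,d\eta .$$
By (2.2) and Lemma 2.3, $\int_{|\eta|\le b^i}\Sigma_j|\hat\mu|^4\le4\int_{\mathbb T^2}\Sigma_i\Sigma_{i+j}\le Cb^{(1-\gamma)i}$. Now sum over the shells $|\eta|\asymp b^i$. The second integral equals $2b^{-j}\int_{\mathbb R^2}\Sigma_j^2\,W(|\eta|)|\eta|^{-1}d\eta$, and Lemma 2.3 applies again. $\square$

Put $h_k=g_{k+1}-g_k$ and
$$\epsilon_{n,k}(\theta)=b^{-n}\sum_{a\ne a'\in\mathcal D_n}\big|h_k\big((a-a')_\theta\big)\big|.$$
Keeping only the pairs with the same first digit shows that $\epsilon_{n,k}\le\epsilon_{n+1,k}$.

**Proposition 2.5.** *We have $\epsilon_{n,k}\le b^{-ck}$ outside a set of measure $Cnb^{-ck}$.*

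**Proof.** Write $k=i+r$, where $i=\lfloor\kappa k\rfloor$ and $\kappa$ is a small constant. By Lemma 2.4, the set $\Gamma=\{\|h_i\|_2^2\le b^{-\gamma i/2}\}$ has complement of measure at most $Cb^{-\gamma i/2}$. Express $h_k$ through $h_i$ by (2.3). Lemmas 2.2 and 2.1 give
$$\int_\Gamma\epsilon_{n,k}\le C(n+r+1)b^{-\gamma i/4}+Cb^{2i-cr}.$$
Chebyshev's inequality finishes the proof. $\square$

In the rest of the paper we write
$$R=b^m,\qquad l=Am,$$
where $A\ge5$ is a large fixed integer. By (2.3), $|\Delta_{k+1}-\Delta_k|\le\epsilon_{1,k}$. So if $A$ is large enough, then outside a set of measure $C/R$,
$$|\Delta_k-\Delta_l|\le R^{-3}\quad\text{for all }k\ge l.\tag{2.6}$$

## 3. From energy to length

The aim of this section is the following recursion. It is essential that $l$ is not required to grow with $N$.

**Proposition 3.1.** *Let $A$ and $N$ be large, and let $b\le R\le N^2$. Outside a set of measure $C/R$, the inequality $\Delta_l\ge R^{-2}$ implies*
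$$L_{2N}\le\frac14L_N+\frac CN\Big(\frac{E_l}{\Delta_l}+R^{1/2}\Big).$$

We need three lemmas on triples. A *$\Lambda$-kernel* is a $\Lambda$-Lipschitz function $F(\theta,s,s')$ with values in $[0,\Lambda]$ that vanishes unless $|s|,|s'|\le C$. Write
$$F[a_1,a_2,a_3]=F\big(\theta,(a_2-a_1)_\theta,(a_3-a_1)_\theta\big).$$
Relabelling the three points changes $(s,s')$ by one of six unimodular maps, so we may do it freely. Define
$$F^{(j)}(\theta,s,s')=b^{-j}\sum_{z_1,z_2,z_3\in\mathcal D_j}F\big(\theta,\,b^js+(z_2-z_1)_\theta,\,b^js'+(z_3-z_1)_\theta\big).$$
Then $F^{(j)}[a_1,a_2,a_3]$ is $b^{-j}$ times the sum of $F$ over the triples of descendants.

A triple of diameter $D>0$ can be labelled so that
$$a_2-a_1=v,\quad |v|=D,\quad a_3-a_1=\kappa v+w,\quad w\perp v,\quad 0\le\kappa\le\tfrac12.\tag{3.1}$$

**Lemma 3.2.** *Let $F$ be a $\Lambda$-kernel, and let an integer triple be labelled as in (3.1). Suppose that for each $\theta\in\Gamma$ there is a continuous integrable function $\phi(t)\ge\int F(\theta,s,\kappa s+t)\,ds$ with*
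$$\int\big|\hat\phi(b^{-j}\xi)\,\hat\nu_j(\xi)\,\hat\nu_j((1-\kappa)\xi)\,\hat\nu_j(\kappa\xi)\big|\,d\xi\le\epsilon.\tag{3.2}$$
*Then $\int_\Gamma F^{(j)}[a_1,a_2,a_3]\,d\theta\le C(\epsilon/D+\Lambda b^{3j}/D^2)$.*

**Proof.** The integrand vanishes unless $|v_\theta|,|w_\theta|\le C$, and this forces $|w|\le C$. For any $\beta\in\mathbb R$, a change of variable gives
$$\int F^{(j)}(\theta,s,\kappa s+\beta)\,ds\le\iiint b^j\phi\big(b^j(\beta+y_3-(1-\kappa)y_1-\kappa y_2)\big)\,d\nu_j^{\otimes3}(y).$$
By Fourier inversion this is at most $\epsilon$. Apply Lemma 2.2 to $F^{(j)}(\theta,s,\kappa s+w_\theta)$. $\square$

Call a triple *$\theta$-aligned* if its projection has diameter at most $6r_0$. The ancestors of a $\theta$-aligned triple are $\theta$-aligned.

**Lemma 3.3.** *Let $q\ge2$ and $\bar E\ge1$, and suppose that $E_q\le\bar E$ on $\Gamma$. Then, for every $n$,*
$$\int_\Gamma b^{-n}\,\#\{\theta\text{-aligned triples in }\mathcal D_n^3\text{ of diameter at most }b^q\}\,d\theta\le(C\bar E)^{C\log q}.$$

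**Proof.** Let $t(u)=\sup_nb^{-n}\sum(1+D)^{-1}$. The sum is over the triples in $\mathcal D_n^3$ of diameter $D\le b^u$ that are $\theta$-aligned for some $\theta\in\Gamma$. The integral is at most $Ct(q)$, and $t(u)$ is bounded for bounded $u$. So it suffices to prove $t(u)\le C\bar E\,t(0.95u)$ for $C\le u\le q$.

Consider the triples with $D>b^{0.95u}$, and put $j=\lceil u/10\rceil$. Their ancestors $j$ generations back have diameter $\bar D$ with $b^{3j}\le\bar D\le b^{0.95u}$. On the $b^{-0.95u}$-neighbourhood $\Gamma'$ of $\Gamma$ we have $E_j\le2\bar E$, by Lipschitz continuity.

Take a fixed kernel $F$ equal to $1$ for $|s|,|s'|\le7r_0$. Each of our triples has $F=1$ on an arc of $\Gamma'$ of length $1/D$. With $\phi=C\varphi(\cdot/C)$, the Cauchy–Schwarz inequality and (2.5) give (3.2) with $\epsilon=C\bar E$. Therefore, summing over the descendants of one ancestor triple,
$$b^{-j}\sum\frac1D\le\int_{\Gamma'}F^{(j)}[\bar a_1,\bar a_2,\bar a_3]\,d\theta\le\frac{C\bar E}{\bar D}.$$
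Now sum over the ancestor triples. $\square$

Let $a_0=0$ and $a_{n+1}=ba_n+d_{n+1}$, where the $d_n$ are independent and uniform in $\mathcal D$. We write $\mathbf E$ for the expectation. The *multiplicity* of $a\in\mathcal D_n$ is
$$M(a)=\#\{a'\in\mathcal D_n:\ |(a'-a)_\theta|\le40r_0\}.$$
Clearly $M(a_{n+1})\le bM(a_n)$. Call $a$ *light* if $a$ and all its ancestors have multiplicity at most $bN$. Put
$$k=\lceil\log^2N\rceil,\qquad h=g_k-g_l,\qquad V_n=\sum_{a'\in\mathcal D_n}h\big((a'-a_n)_\theta\big).$$
Let $V^*$ be the maximum of $|V_n|$ over those $n\le N$ for which $a_n$ is light.

**Lemma 3.4.** *If $N$ is large and $l\le k$, then $\mathbf EV^*\le(b^{-cl}+N^{-1/4})N$ outside a set of measure $C(b^{-cl}+k^{-2})$.*

**Proof.** Put $p=k^2$ and $r=k^3$. Define
$$\Xi_j(s)=\sum_{z\in\mathcal D_j}h(b^js+z_\theta),\qquad H_j(s,s')=\int\Xi_j(s-y)\,\Xi_j(s'-y)\,d\nu_j(y).$$
Thus $H_j=(h\otimes h)^{(j)}$ and $|\hat\Xi_j(\xi)|=|\hat\nu_j(\xi)|\,\hat h(b^{-j}\xi)$. In particular $\|\Xi_j\|_2^2=\int\Sigma_j(\zeta\theta)\hat h(\zeta)^2d\zeta$. Let $\Gamma$ be the set where
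$$E_{k^5}\le k^7,\qquad \|\Xi_{p+r}\|_2^2\le b^{-\gamma l/2},\qquad \int|\hat\nu_j(\xi)|^4W(b^{-j}\xi)\,d\xi\le b^{-\gamma j/2}\quad(j=p,r).$$
By (2.5) and Lemma 2.4, its complement has measure at most $C(b^{-cl}+k^{-2})$. We shall prove, for $n\le N$,
$$\int_\Gamma\mathbf E\big[V_n^2\,;\ a_n\text{ light}\big]\,d\theta\le CNb^{-\gamma l/2}+N^{o(1)}.\tag{3.3}$$
Summing over $n$ and applying Chebyshev's inequality then gives the lemma.

Put $n'=n-p-r$. Call two points *far* if $n'\ge0$ and their ancestors in $\mathcal D_{n'}$ are at least $b^{k^4}$ apart.

**Step 1: points not far from $a_n$.** These lie within $b^{2k^4}$ of $a_n$, and $|h|\le k^7$ on $\Gamma$. By Lemma 3.3, their part of $V_n$ contributes at most $k^{C\log k}=N^{o(1)}$ to (3.3).

**Step 2: far points with a common ancestor.** Expand the square of the far part of $V_n$. The terms whose two points have the same ancestor in $\mathcal D_{n'}$ form a sum of squares, so for them we may drop lightness. Their expectation is then
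$$b^{-n'}\sum_{\bar a,\bar a'\in\mathcal D_{n'}\ \mathrm{far}}H_{p+r}(s,s),\qquad s=(\bar a'-\bar a)_\theta.$$
Since $\int H_{p+r}(s,s)\,ds=\|\Xi_{p+r}\|_2^2$, Lemma 2.2 and (2.1) bound its integral over $\Gamma$ by $CN(b^{-\gamma l/2}+b^{Cr-k^4})$.

**Step 3: the other terms.** Before expanding the square, we weaken lightness of $a_n$ to lightness of $a_{n-p}$. We can then average over the last $p$ digits. With $F=|H_p|$, the terms not treated in Step 2 are bounded by
$$b^{-n'-r}\sum F[a,a',a'']\,\mathbf 1_{\{a\text{ light}\}}.\tag{3.4}$$
Here $a,a',a''\in\mathcal D_{n'+r}$ have three different ancestors in $\mathcal D_{n'}$, and these ancestors have diameter at least $b^{k^4}$.

We have $|\hat H_p(\xi,\xi')|=|\hat\Xi_p(\xi)\hat\Xi_p(\xi')\hat\nu_p(\xi+\xi')|$ and $\hat h^2\le Cb^{2k}W$. Use $2|\hat\nu_p(\xi)\hat\nu_p(\xi')|^2\le|\hat\nu_p(\xi)|^4+|\hat\nu_p(\xi')|^4$, and integrate the remaining variable by (2.5). This gives $\|H_p\|_2^2\le Cb^{4k}E_pb^{-\gamma p/2}$ on $\Gamma$.

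Hence $F$ is a $\Lambda$-kernel with $\Lambda=b^{Cp}$, it vanishes on triples that are not aligned, and
$$\iint F\,ds\,ds'\le\epsilon:=b^{-cp}\quad\text{on }\Gamma.$$
We may assume $\Lambda^{-1}\le\epsilon$. We show that the integral of (3.4) over $\Gamma$ is $o(1)$, by splitting it into two cases.

**Case 1: the shortest side of the ancestor triangle is at most $\Lambda^{-2}$ times the longest.** Label the triple as $a_1,a_2,a_3$ so that $u=a_3-a_1$ and $v=a_2-a_1$ satisfy $|u|\le C\Lambda^{-2}|v|$. Put
$$\phi(\theta,t)=\int F(\theta,s,t)\,ds+\Lambda^{-1}\mathbf 1_{\{|t|\le7r_0\}}.$$
Let $I$ be one of the two arcs of $\{|v_\theta|\le6r_0\}$. We need only consider $I$ if it contains some $\theta^*\in\Gamma$ at which the triple is aligned and has a light point. On $I$, both $\theta$ and $u_\theta$ vary by at most $C\Lambda^{-2}$. Therefore
$$\int_IF(\theta,v_\theta,u_\theta)\,d\theta\le C\int_I\phi(\theta,u_\theta)\,d\theta,\qquad\text{and}\qquad\int\phi(\theta,t)\,dt\le C\epsilon\ \text{ on }I.$$

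For fixed $a_1$, these arcs overlap at most $bN$ times. Indeed, among the arcs containing a given direction, take the one with $|v|$ largest. At its point $\theta^*$, the points $a_2$ of all these arcs project within $30r_0$ of $a_1$, hence within $40r_0$ of a light point.

Sum over $a_2$, and apply Lemmas 2.2 and 2.1 to the pairs $(a_1,a_3)$. The total is at most $CN(N\epsilon+\Lambda b^{-cr})=o(1)$.

**Case 2: all other ancestor triangles.** Label the ancestors as in (3.1). Their descendants contribute at most $b^{-n'}F^{(r)}$. They contribute nothing unless, for some $\theta$, the ancestors are aligned and one of them is light. In that case $|w|\le10r_0$, and so $\kappa\ge\Lambda^{-2}/2$. At this same $\theta$, every possible third vertex for the given longest side projects within $40r_0$ of the light vertex. So each longest side occurs in at most $CN$ contributing triangles.

The function $\phi_0(t)=\int F(\theta,s,\kappa s+t)\,ds$ is $C\Lambda$-Lipschitz. It is thus majorized by $\phi=\phi_0*\varphi_q+C\Lambda^{-1}\varphi(\cdot/C)$, where $b^q=\Lambda^2$. On $\Gamma$ we have $|\hat\phi(\zeta)|\le C\epsilon\min(1,\Lambda^4\zeta^{-2})$.

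Consider (3.2) with $j=r$. By (2.5), the range $|\xi|\le b^r$ gives at most $C\epsilon E_r$. On the remaining range, Hölder's inequality with exponents $4,2,4$ and weight $W(b^{-r}\xi)$ gives at most
$$C\Lambda^4\,b^{-\gamma r/8}E_r^{1/2}(E_r/\kappa)^{1/4}\le\epsilon.$$
By Lemma 3.2 and (2.1), the total is at most $CN^2(\epsilon k^7+\Lambda b^{3r-k^4})=o(1)$. This proves (3.3). $\square$

**Proof of Proposition 3.1.** Outside a set of measure $C/R$ we have (2.6) and $\epsilon_{N,k}\le b^{-ck}$. Since $\Delta_l\ge R^{-2}$, it follows that $\Delta_l/2\le\Delta_k\le2\Delta_l$ and $\epsilon_{N,k}\le\Delta_k/8$.

Put $U_n=\sum_{a'\in\mathcal D_n}g_k((a'-a_n)_\theta)$. By (2.3),
$$\mathbf E[U_{n+1}\mid a_n]=U_n+\Delta_k+\sum_{a'\ne a_n}h_k\big((a'-a_n)_\theta\big).$$
For $K\ge1$, let $\tau$ be the smaller of $N$ and the first $n$ with $M(a_n)>K$. Then $M(a_n)\le bK$ for $n\le\tau$, and
$$\mathbf EU_\tau\ge\Delta_k\,\mathbf E\tau-N\Delta_k/8.$$

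Suppose that $\mathbf EU_\tau\le N\Delta_k/8$. Then $\tau=N$ has probability at most $1/4$. By self-similarity, the corresponding cylinders contribute at most $L_N/4$ to $L_{2N}$. The neighbourhoods of the projections of the other stopped cylinders lie in the set where the Hardy–Littlewood maximal function of $\mu_\theta$ exceeds $cK$. Hence
$$L_{2N}\le L_N/4+C/K.$$
This inequality is trivial for $K<1$. It remains to choose $K$.

If $R>k^2$, use $U_\tau\le bKE_k$ and take $K=N\Delta_k/(8bE_k)$. By (2.6), $E_k/\Delta_k\le2E_l/\Delta_l+4k$, and $k\le R^{1/2}$.

If $R\le k^2$, take $K=N\Delta_k/(16bE_l)$. By (2.4), $K\le N$. So $a_\tau$ is light and $U_\tau\le bKE_l+V^*$. For large $A$, Lemma 3.4 gives $\mathbf EV^*\le N\Delta_k/16$ outside a set of measure $C/R$. $\square$

## 4. Product-form directions

There can be infinitely many product-form directions, but only for product sets.

**Lemma 4.1.** *If there are infinitely many product-form directions, then $\mathcal D=d_0+\mathcal Au+\mathcal Bu'$ for independent vectors $u,u'$ and finite sets $\mathcal A,\mathcal B\subset\mathbb R$. The product-form directions accumulate only at the normals of $u$ and $u'$.*

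**Proof.** For a product-form direction there is a bijection $d\mapsto(\varepsilon_i(d))_i$ from $\mathcal D$ onto $\prod_i\mathcal E_i$, with all $\#\mathcal E_i\ge2$, such that
$$d_\theta=\beta+\lambda\sum_ib^{l_i}\varepsilon_i(d).$$
There are finitely many such bijections. Consider one that serves infinitely many directions. Two independent ones among them give $d=d_0+\sum_i\varepsilon_i(d)u_i$ for some vectors $u_i$. The functions $1,\varepsilon_0,\varepsilon_1,\dots$ are linearly independent, so all these directions satisfy $(u_i)_\theta=\lambda b^{l_i}$.

If three of the $u_i$ were pairwise non-parallel, we would get infinitely many integer solutions of an equation $\alpha b^x+\alpha'b^y=1$ with $\alpha\alpha'\ne0$. This is impossible. So the $u_i$ lie on two lines, which are parallel to the sides of the parallelogram $\operatorname{conv}\mathcal D$. The last assertion follows from $(u_i)_\theta/(u_j)_\theta\in b^{\mathbb Z}$. $\square$

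**Lemma 4.2.** *Let $\theta_0$ be a product-form direction and let $\delta>0$ be small. With constants depending also on $\theta_0$:*

*(i) if $|\theta-\theta_0|=\delta$ and $Cb^{-k}\le\delta\le c/k$, then $E_k\le C$ and $\Delta_k\ge c\delta$;*

*(ii) $\int_{|\theta-\theta_0|\le\delta}E_n\,d\theta\le C\delta(1+n\delta)$.*

**Proof.** The set $J=\pi_{\theta_0}T$ is a finite union of intervals. Comparing measures shows that the projections of the cylinders $b^{-r}(T+a)$, $a\in\mathcal D_r$, have disjoint interiors. Hence $\mu_{\theta_0}$ is normalized Lebesgue measure on $J$. Write $\mu=\sum_d\mu^d$ according to the first digit. By (2.3),
$$\Delta_k=\sum_{d\ne d'}\iint\varphi_{k+1}\big((y-x)_\theta\big)\,d\mu^d(x)\,d\mu^{d'}(y).\tag{4.1}$$

Call $\beta$ a *junction* if the projections of two different cylinders of level $1$ meet at $\beta$. There are finitely many junctions. For each $r$, a single cylinder of level $r$ contains all points of $T$ that project into $(\beta-cb^{-r},\beta)$. These cylinders shrink to a point $x_\beta$. The cylinders to the right of $\beta$ shrink in the same way to a point $y_\beta$.

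Suppose that $x,y\in T$ and $x_{\theta_0}<\beta<y_{\theta_0}$. With $t=(y-x)_{\theta_0}$ and $|\theta-\theta_0|\le\delta$, we obtain
$$y-x=y_\beta-x_\beta+O(t),\qquad (y-x)_\theta=(y_\beta-x_\beta)_\theta+t\,(1+O(\delta)).\tag{4.2}$$
For large $k$, almost every pair contributing to (4.1) is of this form, up to order, with $t\le C(\delta+b^{-k})$. So it lies in the two distinguished cylinders of a level $r\le k$ with $b^{-r}\asymp\delta+b^{-k}$. A pair of cylinders $a,a'\in\mathcal D_r$ contributes $b^{-r}g_{k+1-r}((a-a')_\theta)$. Thus
$$\Delta_k\le C(\delta+b^{-k})E_k,\qquad\text{and so}\qquad E_k\le Ce^{Ck\delta}.\tag{4.3}$$
For bounded $k$ this is trivial. Also, if $(y_\beta-x_\beta)_\theta\ge0$, then (4.2) forces $t\le2b^{-k}$, and the junction $\beta$ contributes at most $Cb^{-k}$.

(ii) Let $b^{-k}\le\delta$. A junction with $x_\beta=y_\beta$ contributes at most $C\delta$ to $\Delta_k$. At any other junction, the relevant pairs have total mass at most $C\delta^2$ and satisfy $|x-y|\ge c$. For such a pair, $\int\varphi_{k+1}((y-x)_\theta)\,d\theta\le C$. Hence $\int_{|\theta-\theta_0|\le\delta}\Delta_k\le C\delta^2$. For smaller $k$ use (4.3).

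(i) On each side of $\theta_0$, some junction satisfies $(x_\beta-y_\beta)_\theta\ge c\delta$. Otherwise $\Delta_k\le Cb^{-k}$ on an arc, and by (2.5) $\pi_\theta T$ would have positive measure on this arc. That contradicts Theorem 1.1(i) for irrational slopes.

Let $c_0$ be the length of the shortest component of $J$. Choose $r$ with $b^r(x_\beta-y_\beta)_\theta\in[c_0/b,c_0]$, so that $b^{-r}\asymp\delta$. For the two distinguished cylinders $a,a'\in\mathcal D_r$,
$$s:=(a-a')_\theta=(a-a')_{\theta_0}+b^r(x_\beta-y_\beta)_\theta+O(\delta).$$
A component of $J+(a-a')_{\theta_0}$ ends where a component of $J$ begins. Therefore $|(J+s)\cap J|\ge c$.

At $\theta_0$, the functions $g_j(s)$ converge uniformly to $|(J+s)\cap J|/|J|^2$. So $g_j(s)\ge c_1$ at $\theta$, with $c_1$ independent of $j$, provided that $j$ is fixed and large and $\delta$ is small. By (2.4) and (4.3),
$$|g_{k+1-r}(s)-g_j(s)|\le C(k\delta+b^{-j})\le c_1/2.$$
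Hence $\Delta_k\ge b^{-r}g_{k+1-r}(s)\ge c\delta$. $\square$

We next recognize product-form directions from $f=\log|P|$. We use the Turán–Nazarov inequality [N]: if $p$ is an exponential sum with at most $b$ real frequencies, and $E$ is a measurable subset of an interval $I$, then
$$\sup_I|p|\le(C|I|/|E|)^{b-1}\sup_E|p|.$$
Let $\varpi_z$ be the Poisson measure of $z=x+iy$, $y>0$. Thus
$$\int e(\lambda\xi)\,d\varpi_z(\xi)=e(\lambda x)\,e^{-2\pi y|\lambda|}.\tag{4.4}$$
If $p\not\equiv0$ has non-negative frequencies, then
$$\log|p(z)|\le\int\log|p|\,d\varpi_z,\qquad \varpi_z\{|p|\le t|p(z)|\}\le Ct^{1/(b-1)}.\tag{4.5}$$
The first inequality is Jensen's. For the second, put $I_j=[x-2^jy,x+2^jy]$. Then $\sup_{I_j}|p|\le C^{j+1}\sup_{I_0}|p|$, and so the first inequality gives $|p(z)|\le C\sup_{I_0}|p|$. Now apply the Turán–Nazarov inequality on each $I_j$.

Let $\operatorname{gap}(\theta)$ be the difference between the two smallest of the $b$ numbers $d_\theta$. Fix $\theta_0$ with $\operatorname{gap}(\theta_0)>0$, and let $d^*$ minimize $d_{\theta_0}$. For a function $H$ on $\mathbb T^2$ put
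$$H_\lambda(\eta)=\lim_{y\to\infty}\int H(\eta+\xi\theta_0)\,e(-\lambda\xi)\,d\varpi_{iy}(\xi).$$
For a trigonometric polynomial, this keeps the terms whose frequency $u$ has $u_{\theta_0}=\lambda$.

The function $p(\xi)=e(-d^*_{\theta_0}\xi)P(\eta+\xi\theta_0)$ satisfies $|p(iy)|\to1$. So by (4.5), $f$ differs from the Lipschitz function $f^t=\max(f,\log t)$ by at most $Ct^{1/(b-1)}$ in the mean, on every line of direction $\theta_0$. Consequently the $f_\lambda$ exist and $f_0\ge0$. Moreover, the $f_\lambda$ are bounded and equicontinuous, uniformly in $\lambda$ and $\theta_0$.

**Proposition 4.3.** *If $\operatorname{gap}(\theta_0)>0$ and $\theta_0$ is not a product-form direction, then one of the following holds, with constants independent of $\theta_0$.*

*(a) $f_0(0)\ge c$.*

*(b) There is a set $\mathcal K\subset[c\operatorname{gap}(\theta_0),C]$ with $\#\mathcal K\le C$ such that*
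$$\|f_\lambda\|_\infty\le C\sum_{\kappa\in\mathcal K,\ \kappa\le\lambda}\kappa/\lambda\qquad(\lambda>0).\tag{4.6}$$
*Moreover, for some $\omega\in[1,b)$, the function $\Psi_\omega(\eta)=\sum_{j\in\mathbb Z}f_{b^j\omega}(b^{-j}\eta)$ satisfies $|\Psi_\omega(0)|\ge1/(2b)$.*

**Proof.** The number $\int_{\mathbb T^2}f\ge0$ is the logarithmic Mahler measure of $P$. We use Kronecker's theorem and its extension to several variables ([Bo], [Sm]): an integer polynomial of logarithmic Mahler measure $0$ is, up to sign, a monomial times a product of cyclotomic polynomials evaluated at Laurent monomials.

Suppose that $\int f>0$. Approximate $f^t$ by a trigonometric polynomial, for a small fixed $t$. We see that $f_0(0)\ge\frac12\int f$ unless $\theta_0$ is normal to one of its finitely many non-zero frequencies. So (a) holds except for finitely many rational directions with $f_0(0)=0$.

For each of these, $P(\eta+\xi\theta_0)$ is an exponential times a polynomial of bounded degree in $e(\kappa\xi)$, for a fixed $\kappa$. The $q$-th Fourier coefficient of $\log|e(\xi)-z|$ has modulus at most $1/(2|q|)$. This gives (4.6). At $\eta=0$, Kronecker's theorem gives
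$$\sum_de\big((d-d^*)_{\theta_0}\xi\big)=\prod_{\lambda>0}\big(1-e(\lambda\xi)\big)^{n_\lambda},\tag{4.7}$$
with finitely many non-zero integers $n_\lambda$.

Suppose that $\int f=0$. Then $P$ is, up to sign, a monomial times a fixed product of integer powers of binomials $1-e(\langle u,\eta\rangle)$. Each $u$ is parallel to two opposite sides of $\operatorname{conv}\mathcal D$, so $\operatorname{gap}(\theta_0)\le C|u_{\theta_0}|$. We again obtain (4.6), with $\mathcal K=\{|u_{\theta_0}|\}$, and (4.7).

Put $\bar n(\lambda)=\sum_{j\in\mathbb Z}n_{b^j\lambda}$. We claim that $\bar n\not\equiv0$. Otherwise (4.7) equals $B(b\xi)/B(\xi)$, where $B$ is a product of the same form. The value at $0$ is $b$, so $B$ has a simple zero there. By telescoping, the Fourier transform of a translate of $\mu_{\theta_0}$ is a constant times $B(\xi)/\xi$. In particular, $B$ is entire.

Group the factors of $B$ by commensurability of the $\lambda$. Each group is periodic, and different groups share no zero or pole other than $0$. So each group is a polynomial in one exponential, and $B$ is an exponential sum. Thus $\mu_{\theta_0}$ has a step function as its density. This makes $\theta_0$ a product-form direction, which proves the claim.

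The Fourier series of $\log|1-e(\xi)|$ gives the absolutely convergent formula
$$\Psi_\omega(0)=-\frac12\sum_{q\ge1}\frac{\bar n(\omega/q)}q .$$
Writing $\operatorname{mob}$ for the Möbius function, we get
$$\sum_{s\mid b}\frac{\operatorname{mob}(s)}s\,\Psi_{\omega/s}(0)=-\frac12\sum_{\gcd(q,b)=1}\frac{\bar n(\omega/q)}q.$$
The support of $\bar n$ is finite modulo $b^{\mathbb Z}$, and no integer $q>1$ prime to $b$ is a power of $b$. So some $\omega$ in the support has $\bar n(\omega/q)=0$ for all such $q$. For this $\omega$ the right side has modulus at least $1/2$. Since $\Psi_{b\omega}(0)=\Psi_\omega(0)$, (b) follows. $\square$

## 5. Growth of the energy

**Proposition 5.1.** *For large $m$ there is a set of measure at most $m^C/R$ with the following property. If $\theta$ is outside this set, and at distance at least $R^{-1/3}$ from every product-form direction, then*
$$E_{4l}-E_l\ge\exp(m^{1/5})\,E_l/R.$$

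Let $d^*$ minimize $d_\theta$. Define
$$P_j(z)=\sum_de\big(b^{-j}(d-d^*)_\theta z\big),\qquad G=\prod_{j=1}^{3l}\frac{P_j}b,\qquad d\rho(x)=|G(x+iR)|^2\,\hat\varphi(b^{-l-m}x)\,dx.$$
The Fourier transform of $\rho$ is non-negative. Put $X=b^{2l+4m}$. Call $x$ *regular* if $|x|\le X$ and $|P_j(x+iR)|\ge1/m$ for all $j\le3l$.

**Lemma 5.2.** *We have $\rho(\mathbb R)\ge cE_l/R$. If $\operatorname{gap}(\theta)\le b^{-\sqrt m}$, then $\rho(\mathbb R)\ge c\,2^{\sqrt m}E_l/R$. The points that are not regular have measure $o(\rho(\mathbb R))$, uniformly in $\theta$.*

**Proof.** Let $\nu$ be the law of $\sum_{j\le3l}b^{-j}(d_j-d^*)_\theta$. Then
$$\rho(\mathbb R)=\iint e^{-2\pi R(s+s')}\varphi_{l+m}(s-s')\,d\nu(s)\,d\nu(s').$$
Take an initial word of length $m$ whose partial sum is at most $C/R$. Since $|\hat\nu_{3l-m}|\ge|\hat\mu_\theta|$, the pairs beginning with this word contribute at least $cE_l/R$. The word $d^*\cdots d^*$ always qualifies. If the gap is small, its last $\lfloor\sqrt m\rfloor$ letters may be chosen freely among the two lowest digits.

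The exponential sum $|P_j(x+iR)|^2-1$ has non-negative coefficients. So deleting the factor $|P_j|^2$ from $\rho$ does not increase the total mass. Hence $\rho\{|P_j(x+iR)|<1/m\}\le m^{-2}\rho(\mathbb R)$. Finally, $\rho\{|x|>X\}\le CR^{-2}$. $\square$

**Proof of Proposition 5.1.** Write $\varpi^x=\varpi_{x+iR}$ and $d\sigma^x(\xi)=\Sigma_l(\xi\theta)\,d\varpi^x(\xi)$. For $|\xi|\le2X$, (2.2) gives $|G(\xi)|^2\Sigma_l(\xi\theta)\le4b^l|\hat\mu_\theta(b^l\xi)|^2$. Therefore
$$\int_{\mathbb R}\int_{1\le|\xi|\le2X}|G|^2\,d\sigma^x\,dx\le4\int_{b^l\le|\zeta|\le2Xb^l}|\hat\mu_\theta(\zeta)|^2\,d\zeta\le C(E_{4l}-E_l).\tag{5.1}$$
We shall compare the inner integral with $|G(x+iR)|^2$.

**Step 1: the exceptional set.** Let $t=m^{-C_1}$, with $C_1$ large. Choose real trigonometric polynomials $Q,Q'$ on $\mathbb T^2$, with frequencies of length at most $M\le m^C$, such that
$$|Q-f^t|\le m^{-4},\qquad \mathbf 1_{\{|P|\le t\}}\le Q'\le\mathbf 1_{\{|P|\le2t\}}+m^{-4}.$$
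Let $j_0=O(\log m)$ be the least integer with $b^{j_0}\ge8M$. Let $\mathcal U$ be the set of sums of four vectors $b^{-j}u$, where $1\le j\le3l$, $u\in\mathbb Z^2$ and $|u|\le M$. Put
$$Z(\theta)=b^{-l}\sum_{u\in\mathcal U}\ \sum_{\substack{a,a'\in\mathcal D_l\\|a-a'+u|\ge b^{-j_0}}}\exp\big(-2\pi R\,|(a-a'+u)_\theta|\big).$$
We have $\#\mathcal U\le m^C$ and $\int e^{-2\pi R|v_\theta|}d\theta\le C/(R|v|)$. So (2.1) gives $\int Z\le m^C/R$.

Remove the directions with $Z>m^{-C_2}$ or $E_l>Rm^{-3}$. They have measure at most $m^C/R$. All exponential sums below have coefficients bounded by a fixed power of $m$, and we choose $C_2$ accordingly.

By (4.4), the following two comparisons hold for all $x$. First, for $H\in\{Q,Q'\}$ and $j\le j_0$,
$$\int H(b^{-j}\xi\theta)\,d\sigma^x=\int_{\mathbb T^2}H(\eta)\,\Sigma_l(b^j\eta)\,d\eta+O(m^{-4}),\tag{5.2}$$
because every non-zero frequency involved has length at least $b^{-j_0}$. Second, if $H(\xi)=\sum c_ue(u_\theta\xi)$ is a sum over $u\in\mathcal U$ with $|u|\le1/2$, then
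$$\int H\,d\sigma^x=\int H\,d\varpi^x+O(m^{-4}),\tag{5.3}$$
because all terms with $a\ne a'$ are counted in $Z$. In particular $\sigma^x(\mathbb R)=1+O(m^{-4})$. As $x$ is arbitrary, $\int_I\Sigma_l(\xi\theta)\,d\xi\le CR$ on every interval $I$ of length $R$.

**Step 2: Jensen's inequality.** Let $x$ be regular, and let
$$\Omega=\{\xi:\ 1\le|\xi|\le2X,\ \ |P_j(\xi)|>t\text{ for all }j\le3l\}.$$
We have $\sigma^x\{|P_j|\le t\}\le Cm^{-4}$. For $j\le j_0$ this follows from (5.2) and Lemma 2.3(ii). For $j>j_0$ it follows from (5.3) and (4.5). Also $\sigma^x\{|\xi|<1\}\le CE_l/R$ by (2.5), and $\sigma^x\{|\xi|>2X\}\le CR/X$. Thus $\sigma^x(\Omega^c)\le Cm^{-3}$.

Put $S=S'+S''$, where
$$S'(\xi)=\sum_{j=1}^{j_0}Q(b^{-j}\xi\theta),\qquad S''(\xi)=\sum_{j=j_0+1}^{3l}Q(b^{-j}\xi\theta)-\sum_{j=1}^{3l}\log|P_j(x+iR)|.$$
Both are bounded by $Cm\log m$, and $|G(\xi)|^2\ge\frac12e^{2S(\xi)}|G(x+iR)|^2$ on $\Omega$.

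Since $Q$ is bounded above, (5.2) and Lemma 2.3(ii) give $\int|S'|\,d\sigma^x\le C\log m$. By (5.3),
$$\int S''\,d\sigma^x\ge\sum_{j=j_0+1}^{3l}\Big(\int Q(b^{-j}\xi\theta)\,d\varpi^x-\log|P_j(x+iR)|\Big)-C\log m.\tag{5.4}$$
By (4.5), each bracket is at least $-m^{-4}$. Hence $\int S\,d\sigma^x\ge-C\log m$. Removing $\Omega^c$ changes this integral by $o(1)$, so convexity gives
$$\int_\Omega|G|^2\,d\sigma^x\ge m^{-C}|G(x+iR)|^2.$$
If $\operatorname{gap}(\theta)\le b^{-\sqrt m}$, the proposition now follows from (5.1) and Lemma 5.2.

Suppose that the gap is larger. It suffices to show that, on a set of regular $x$ of measure at least $c\rho(\mathbb R)$,
$$\int|S''|\,d\sigma^x\ge cm^{1/4}.\tag{5.5}$$
Indeed, (5.5) and $\int S\,d\sigma^x\ge-C\log m$ give $\int_\Omega S_+\,d\sigma^x\ge cm^{1/4}$. Since $e^{2S}\ge e^{2S_+}-1$, convexity gives $\int_\Omega e^{2S}\,d\sigma^x\ge\exp(cm^{1/4})$. We then conclude in the same way.

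**Step 3: a model direction.** If some $v\in\mathbb Z^2\setminus\{0\}$ has $|v|\le R^{1/10}$ and $|v_\theta|<R^{-1/2}$, let $\theta_0$ be the unit normal of $v$ nearest to $\theta$. Otherwise let $\theta_0=\theta$. In both cases $|\theta-\theta_0|\le2R^{-1/2}$, and
$$v'\in\mathbb Z^2,\quad|v'|\le R^{1/10},\quad v'_{\theta_0}\ne0\quad\Longrightarrow\quad|v'_\theta|\ge R^{-1/2}.\tag{5.6}$$
In the first case this holds because $|v'_{\theta_0}|\ge1/|v|$. The direction $\theta_0$ is not a product-form direction, and $\operatorname{gap}(\theta_0)\ge\frac12b^{-\sqrt m}$. So Proposition 4.3 applies. Note also that $\|Q_\lambda-f_\lambda\|_\infty\le Cm^{-4}$ for all $\lambda$.

Put $\Phi=f_0$ in case (a), and $\Phi=|\Psi_\omega|^2$ in case (b). Then $0\le\Phi\le C$ and $\Phi(0)\ge c$. By (4.6), boundedly many terms approximate $\Psi_\omega$ to any fixed accuracy. So, by equicontinuity, there is a set $\mathcal J$ of at most $C$ integers such that $\Phi(\eta)\ge c$ whenever $\operatorname{dist}(b^{-j}\eta,\mathbb Z^2)\le c$ for all $j\in\mathcal J$.

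Hence, for every $i$, the function $\xi\mapsto\Phi(b^{-i}\xi\theta)$ dominates $c$ times a product of at most $C$ periodic tent functions. This product has non-negative Fourier coefficients and constant term at least $c$. The measure $\int\varpi^x\,d\rho(x)$ has non-negative Fourier transform. Therefore
$$\iint\Phi(b^{-i}\xi\theta)\,d\varpi^x(\xi)\,d\rho(x)\ge c\rho(\mathbb R).$$
Let $\mathcal I$ be the set of even integers in $[m/40,m/20]$. Since $\Phi$ is bounded, there is a set of regular $x$ of measure at least $c\rho(\mathbb R)$ on which
$$\sum_{i\in\mathcal I}\int\Phi(b^{-i}\xi\theta)\,d\varpi^x\ge cm.\tag{5.7}$$
We prove (5.5) for these $x$.

**Case (a).** For $i\in\mathcal I$, the lower bound on the gap gives $P_i(x+iR)=1+o(1)$. By (4.4) and (5.6), the frequencies of $Q-Q_0$ contribute $o(1)$ to $\int Q(b^{-i}\xi\theta)\,d\varpi^x$. So the $i$-th bracket in (5.4) equals $\int f_0(b^{-i}\xi\theta)\,d\varpi^x+o(1)$. By (5.7), $\int S''\,d\sigma^x\ge cm$.

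**Case (b).** For $i\in\mathcal I$ put
$$Y_i(\xi)=\sum_{j=j_0+1}^{3l}Q_{b^{j-i}\omega}(b^{-j}\xi\theta),\qquad Y=\operatorname{Re}\sum_{i\in\mathcal I}Y_i.$$
By (4.6), $Y_i(\xi)=\Psi_\omega(b^{-i}\xi\theta)+o(1)$ uniformly, so $|Y_i|\le C$. The sum $Y_i$ consists of those terms of $S''$ whose frequency vector $b^{-j}u$ has $\theta_0$-component $b^{-i}\omega$. These terms have $j\le i+O(\log m)$, and their $\theta$-components are within $R^{-1/3}$ of $b^{-i}\omega$.

Every other term of $S''$ has $\theta$-component at least $R^{-2/3}$ away from those of $Y_i$. For $j\le m/12$ this follows from (5.6), after multiplying the difference of the two vectors by $b^{\lfloor m/12\rfloor}$. For $j>m/12$ it follows from $|b^{-j}u|=o(R^{-1/20})$. Thus, by (4.4),
$$\int S''\,\overline{Y_i}\,d\varpi^x=\int|Y_i|^2\,d\varpi^x+o(1).$$

Similarly, a product of four of the $Y_i$ and $\overline{Y_i}$ has integral $O(m^{-4})$ unless the corresponding numbers $\pm b^{-i}$ add up to $0$. Since $b^2\ge9$, they must then cancel in pairs. Using (5.3) and (5.7), we obtain
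$$\int S''Y\,d\sigma^x\ge cm,\qquad\int Y^4\,d\sigma^x\le Cm^2.$$
Splitting the first integral at $|Y|=m^{3/4}$ gives
$$cm\le m^{3/4}\int|S''|\,d\sigma^x+Cm\log m\cdot m^{-9/4}\cdot m^2 .$$
The last term is $o(m)$, and (5.5) follows. $\square$

## 6. Proof of Theorem 1.2

If $\#\mathcal D_k<b^k$, then $L_{kn}\le C(b^{-k}\#\mathcal D_k)^n$. This proves (i). It also shows that there is no product-form direction in this case. We now assume that $\#\mathcal D_n=b^n$ for all $n$.

**Lower bounds.** By (2.5) and the Cauchy–Schwarz inequality, $\mathrm{Fav}_n\ge c/n$. If $\theta_0$ is a product-form direction and $1/n\le\delta\le c$, then Lemma 4.2(ii) gives in the same way
$$\int_{\delta/2<|\theta-\theta_0|\le\delta}L_n\,d\theta\ge\frac{c\delta^2}{\delta(1+n\delta)}\ge\frac cn.$$
Summing over dyadic $\delta$, we get $\mathrm{Fav}_n\ge c(\log n)/n$.

**Upper bounds.** Let $\Theta\subset S^1$ be a compact set, some neighbourhood of which contains only finitely many product-form directions. Let $\delta(\theta)$ be the distance to these directions, with $\delta=\infty$ if there are none.

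Fix a large $N$, and let $m_0\le m\le2\log_bN$, where $m_0$ is a large constant. Remove the exceptional sets of (2.6) and of Propositions 3.1 and 5.1, and also the set $\{\delta<1/R\}$. Their total measure is at most $m^Cb^{-m}$.

Take any remaining $\theta\in\Theta$. If $\delta\ge R^{-1/3}$, then
$$3l(\Delta_l+R^{-3})\ge E_{4l}-E_l\ge\exp(m^{1/5})E_l/R,$$
so $E_l/\Delta_l\le R\exp(-m^{1/6})$. If $\delta<R^{-1/3}$, Lemma 4.2(i) gives $E_l/\Delta_l\le C/\delta$. In both cases $\Delta_l\ge R^{-2}$, so Proposition 3.1 applies. Hence the function
$$\psi_N=N\big(L_{2N}-\tfrac14L_N\big)-C/\delta$$
is at most $Cb^m\exp(-m^{1/6})$ on $\Theta$, outside a set of measure $m^Cb^{-m}$. It is at most $CN$ everywhere. Therefore
$$\int_\Theta(\psi_N)_+\le C+C\sum_mm^C\exp(-m^{1/6})+CN\cdot\frac{(\log N)^C}{N^2}\le C.$$

Put $\lambda_N=1$ in case (iii) and $\lambda_N=\log N$ in case (ii). Since $\int\min(N,1/\delta)\le C\lambda_N$, we obtain
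$$2N\int_\Theta L_{2N}\le\frac12\,N\int_\Theta L_N+C\lambda_N.$$
Iterating along powers of $2$, and using that $L_n$ decreases, we get
$$\int_\Theta L_n\le C\lambda_n/n.\tag{6.1}$$
If there are finitely many product-form directions, we take $\Theta=S^1$ and are done.

Otherwise $\mathcal D$ is as in Lemma 4.1. Put $t=u'_\theta/u_\theta$, and apply (6.1) to $\Theta=\{b^{-1}\le|t|\le b\}$. Let $L'_n(t)$ be the measure of the $b^{-n}$-neighbourhood of $T(b,\mathcal A)+tT(b,\mathcal B)$. For $|t|\le b$ we have $L_n(\theta)\asymp L'_n(t)$ and $d\theta\asymp dt$.

The set $T(b,\mathcal A)+b^{-j}tT(b,\mathcal B)$ is a union of at most $b^j$ translates of $b^{-j}(T(b,\mathcal A)+tT(b,\mathcal B))$. So $L'_n(b^{-j}t)\le L'_{n-j}(t)$, and
$$\int_{|t|\le1}L'_n\,dt\le\sum_{1\le j\le n/2}b^{-j}\int_{1\le|t|\le b}L'_{n-j}\,dt+Cb^{-n/2}\le C\,\frac{\log n}n.$$
The range $|t|\ge1$ follows by exchanging $\mathcal A$ and $\mathcal B$. $\square$

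## 7. Some remarks

The proof shows where the logarithm comes from. Near a direction whose tile has finitely many boundary points, a rotation by $\delta$ creates overlaps at a rate of only $\delta$ per generation, and $\int d\delta/\delta$ diverges. All other tile digit sets, including the modulo product-forms of [LLR] that are not strict, are covered by Proposition 4.3. Their classification is therefore not needed.

We used the integrality of $\mathcal D$ for the separation of frequencies and for Kronecker's theorem. We expect the same two orders for real digits satisfying the open set condition, and the single order $1/n$ when the digits affinely span a space of dimension at least three. We have not proved either statement. It would also be interesting to know whether $n\,\mathrm{Fav}_n/\lambda_n$ converges.

## References

[BaV] M. Bateman and A. Volberg, An estimate from below for the Buffon needle probability of the four-corner Cantor set, *Math. Res. Lett.* 17 (2010).

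[BLV] M. Bond, I. Łaba and A. Volberg, Buffon's needle estimates for rational product Cantor sets, *Amer. J. Math.* 136 (2014).

[BoV] M. Bond and A. Volberg, Buffon's needle landing near Besicovitch irregular self-similar sets, *Indiana Univ. Math. J.* 61 (2012).

[Bo] D. W. Boyd, Kronecker's theorem and Lehmer's problem for polynomials in several variables, *J. Number Theory* 13 (1981).

[CSS] A. Chang, P. Shmerkin and V. Suomala, Sharp Favard length of random Cantor sets (2026).

[HS] M. Hochman and P. Shmerkin, Local entropy averages and projections of fractal measures, *Ann. of Math.* 175 (2012).

[JMMR] K. Jia, L. Mangiapanello, C. Marshall and V. Risner, Nearly sharp uniform projection bounds and superlinear Vitushkin inequalities for deterministic self-similar sets, arXiv:2610.22908.

[LM] I. Łaba and C. Marshall, Vanishing sums of roots of unity and the Favard length of self-similar product sets, arXiv:2202.07555.

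[LZ] I. Łaba and K. Zhai, The Favard length of product Cantor sets, *Bull. London Math. Soc.* 42 (2010).

[LW] J. C. Lagarias and Y. Wang, Tiling the line with translates of one tile, *Invent. Math.* 124 (1996).

[LLR] C.-K. Lai, K.-S. Lau and H. Rao, Classification of tile digit sets as product-forms, arXiv:1305.0202.

[LR] Q. Li and H. Rao, Characterization of self-affine tile digit sets on $\mathbb R^n$, arXiv:2401.10574.

[Mar] C. Marshall, Improved power laws for the Favard length problem in all dimensions, arXiv:2509.02882.

[Mat] P. Mattila, Orthogonal projections, Riesz capacities, and Minkowski content, *Indiana Univ. Math. J.* 39 (1990).

[N] F. Nazarov, Local estimates for exponential polynomials and their applications to inequalities of the uncertainty principle type, *St. Petersburg Math. J.* 5 (1994).

[NPV] F. Nazarov, Y. Peres and A. Volberg, The power law for the Buffon needle probability of the four-corner Cantor set, *Algebra i Analiz* 22 (2010).

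[O] A. M. Odlyzko, Non-negative digit sets in positional number systems, *Proc. London Math. Soc.* 37 (1978).

[PS] Y. Peres and B. Solomyak, How likely is Buffon's needle to fall near a planar Cantor set?, *Pacific J. Math.* 204 (2002).

[Sc] A. Schief, Separation properties for self-similar sets, *Proc. Amer. Math. Soc.* 122 (1994).

[Sm] C. J. Smyth, A Kronecker-type theorem for complex polynomials in several variables, *Canad. Math. Bull.* 24 (1981).
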